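\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title{The Computational Threshold of Quantum Spin Systems\\ of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider quantum spin systems with pair interactions of norm at most one on graphs of maximum degree $\Delta$.
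Their partition function can be approximated in polynomial time when $\beta\Delta$ is below a small constant, while the problem is NP-hard once $(\Delta-1)\tanh\beta>1$.
We close this gap to leading order in $\Delta$.
For every fixed local dimension and all large $\Delta$, a deterministic classical algorithm approximates the partition function and the local thermal expectations in polynomial time whenever $\beta\Delta\leq1-\Delta^{-1/200}$.
No commutativity or sign condition is imposed.
The proof rests on a Kirkwood-Salsburg equation around the mean-field state, in which dense parts of the expansion are summed before being estimated.
For Berezin quantizations of bounded classical potentials the estimates are uniform in the spin.
As an application, we show that mean-field theory gives the exact asymptotics of the N\'eel temperature of the quantum Heisenberg antiferromagnet in high dimension, uniformly in the spin.
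\end{abstract}

\tableofcontents

\section{Introduction}
\label{Sec: introduction}

At high temperature the equilibrium state of a quantum spin system is described by convergent expansions \cite{BR}.
These expansions can be turned into efficient algorithms \cite{HMS,MH}, and it is natural to ask at which temperature efficient computation stops being possible.

To make the question precise, fix integers $q\geq2$, $\Delta\geq3$ and a rational $\beta>0$.
An \textbf{instance} consists of a simple graph $(V,\mathcal{E})$ of maximum degree at most $\Delta$, a copy of $\mathbb{C}^q$ at each vertex, and a Hamiltonian
\begin{align}\label{Eq: Hamiltonian}
	H=\sum_{x\in V}\Psi_x+\sum_{\{x,y\}\in\mathcal{E}}\Phi_{xy}\,,
	\qquad
	\|\Phi_{xy}\|\leq1\,.
\end{align}
The one-site terms $\Psi_x$ and the two-site terms $\Phi_{xy}$ are self-adjoint matrices with entries in $\mathbb{Q}+i\mathbb{Q}$.
The \textbf{size} of the instance is its bit length plus $\max_x\|\Psi_x\|$.
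A \textbf{fully polynomial-time approximation scheme} (FPTAS) is a deterministic algorithm which returns $\tr e^{-\beta H}$ with relative error $\varepsilon$, in time polynomial in the size and in $1/\varepsilon$.
The \textbf{computational threshold} $\beta_*(\Delta,q)$ is the supremum of the $\beta$ for which an FPTAS exists.

An upper bound comes from a classical model.
Sly and Sun \cite{SS} and Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV} proved that, unless $\mathrm{NP}=\mathrm{RP}$, the zero-field Ising antiferromagnet on graphs of maximum degree $\Delta$ has no such scheme, even a randomized one, when
\begin{align}\label{Eq: hardness}
	(\Delta-1)\tanh\beta>1\,.
\end{align}
For that model the bound is sharp \cite{SST}.
For general quantum interactions Mann and Helmuth \cite{MH} obtained an FPTAS when $\beta\Delta\leq e^{-4}$.
Thus $\beta_*$ is of order $1/\Delta$ but, as far as we know, the constant has remained undetermined.
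In particular, non-commutativity could have made the problem classically hard at, say, twice the temperature given by \eqref{Eq: hardness}.
We show that this does not happen at large degree.

We follow Drago, Pettinari and van de Ven \cite{DPV} in seeking estimates uniform in the spin for Berezin quantizations, and our proof has two ideas in common with their work.
The first is to remove one site at a time by means of a Kirkwood-Salsburg equation, written for observables whose single-site average vanishes and estimated independently of the size of the spin.
The second is that a positive quantization map pulls a quantum state back to a classical probability measure.
In \cite{DPV} these ideas give uniqueness of KMS states at small $\beta$ and identify their large-spin limits.
Here the small parameter is $1/\Delta$, and we combine the two ideas so that the Kirkwood-Salsburg equation can be solved up to the mean-field temperature.

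Our results are the following.
\begin{enumerate}[(I)]
	\item\label{Item: zeros}
	Suppose that each coupling is weak and that the couplings at any site, multiplied by $\beta$, add up to less than one.
	Theorems \ref{Thm: centred} and \ref{Thm: zeros} show that the partition function has no zeros in a complex neighbourhood of the physical couplings, of width independent of the volume, and that correlations decay exponentially.
	The one-site terms are arbitrary.

	\item\label{Item: threshold}
	Theorem \ref{Thm: threshold} gives an FPTAS, and an algorithm for local expectations, for $\beta\Delta\leq1-\Delta^{-1/200}$ and $\Delta\geq\Delta_0(q)$.
	Hence, if $\mathrm{NP}\neq\mathrm{RP}$,
	\begin{align*}
		\lim_{\Delta\to\infty}\Delta\,\beta_*(\Delta,q)=1
		\qquad\text{for every }q\geq2\,.
	\end{align*}

	\item\label{Item: Neel}
	Theorem \ref{Thm: Neel} shows that the N\'eel temperature of the spin-$j$ Heisenberg antiferromagnet on $\mathbb{Z}^d$, divided by its mean-field value $2d\,j(j+1)/3$, tends to one as $d\to\infty$, uniformly in $j$.
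\end{enumerate}

Several earlier works are close to these results.
Concerning \eqref{Item: threshold}, high-temperature algorithms have been extended to many-body and long-range interactions, \textit{cf.} \cite{MM,PZC,SA}, under conditions which do not reach \eqref{Eq: hardness}.
Sharp results are available for different questions: Vuong \cite{V} locates a computational transition for the transverse-field Ising model, and Kiani \cite{K} determines the separability threshold of Pauli Hamiltonians.
The block criterion of \cite{RF} gives quantum algorithms beyond the high-temperature regime, for chains and for small perturbations of well-mixing systems on graphs of polynomial growth.
Concerning \eqref{Item: Neel}, the existence of order is due to Dyson, Lieb and Simon \cite{DLS}, and our contribution is the matching bound on the disordered side.
Classical counterparts can be found in \cite{BC,KS}.

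The proof of \eqref{Item: zeros} borrows from several sources.
Centring observables with respect to a general product state appears in \cite{DPV2}.
The cancellation of diagrams with a leaf is the principle behind the loop series of \cite{CC}, whose cluster expansion is shown in \cite{MZ} to converge if the loop weights decay fast enough.
The equation for ratios of partition functions follows \cite{GK}, and a separate treatment of large deviations from mean-field behaviour is familiar from Kac models \cite{LMP}.
Proposition \ref{Prop: mean field} adapts the product-state approximation of Brand\~ao and Harrow \cite{BH}, see also \cite{Be,JKR,RT}.
The passage from absence of zeros to algorithms is the method of Barvinok \cite{Ba} and Patel and Regts \cite{PR}.
The new ingredient is the partial resummation of Section \ref{Sec: KS}.

\bigskip

Section \ref{Sec: setting} introduces quantization maps and centred interactions and proves a mean-field bound.
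Section \ref{Sec: KS} derives and solves the Kirkwood-Salsburg equation.
Section \ref{Sec: thresholds} contains the applications and ends with a discussion of what remains open, \textit{cf.} Remark \ref{Rmk: final}.

\section{Quantization maps and centred interactions}
\label{Sec: setting}

This section fixes the class of systems to which the expansion applies.
Section \ref{Subsec: quantization} associates classical symbols with quantum interactions, Section \ref{Subsec: centred} lists our assumptions, and Section \ref{Subsec: mean field} bounds the partition function from above.

\subsection{Quantum spins and their classical symbols}
\label{Subsec: quantization}

Let $V$ be a finite set.
To each $x\in V$ we attach a full matrix algebra $\A_x$, and we set $\A_\Lambda:=\bigotimes_{x\in\Lambda}\A_x$ for $\Lambda\subset V$.
States are identified with density matrices, and $\re A:=(A+A^*)/2$.
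We use the following standard properties of the relative entropy $D(\omega\|\rho):=\tr\omega(\log\omega-\log\rho)$.
It decreases under channels and measurements, it is superadditive when $\rho$ is a product state, and it satisfies Pinsker's inequality $\|\omega-\rho\|_1^2\leq2D(\omega\|\rho)$.
Moreover, for faithful $\rho$ and self-adjoint $H$,
\begin{align}\label{Eq: variational}
	\log\tr e^{\log\rho+H}=\max_\omega\big[\omega(H)-D(\omega\|\rho)\big]\,.
\end{align}

A \textbf{quantization map} at $x$ is given by a probability space $(\Omega_x,m_x)$ and a bounded measurable family of positive matrices $\Pi_x(\sigma)\in\A_x$ with $\int\Pi_x\,\dd m_x=I$.
For bounded measurable $f$ we set
\begin{align*}
	Q_x(f):=\int_{\Omega_x}f(\sigma)\Pi_x(\sigma)\,\dd m_x(\sigma)\,,
\end{align*}
and we define $Q_\Lambda$ in the same way on $\prod_{x\in\Lambda}\Omega_x$, using $\bigotimes_x\Pi_x(\sigma_x)$.
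The subscript is dropped when it is clear.
These maps are unital and completely positive, so that
\begin{align}\label{Eq: Schwarz}
	\|Q(f)\|\leq\|f\|_\infty\,,
	\qquad
	Q(f)^*Q(f)\leq Q(|f|^2)\,,
\end{align}
and $\omega\circ Q_\Lambda$ is a probability measure for every state $\omega$ on $\A_\Lambda$.

\begin{example}\label{Ex: quantization}
	We will need two quantization maps.
	\begin{enumerate}[(i)]
		\item
		The \textbf{Berezin quantization} of spin $j$ has $\Omega=\mathbb{S}^2$ and $\Pi(\sigma)=(2j+1)|j,\sigma\rangle\langle j,\sigma|$, where $|j,\sigma\rangle$ is the coherent state pointing in the direction $\sigma$.
		The spin operators are $S^a=(j+1)Q(\sigma^a)$, \textit{cf.} \cite{L}.

		\item
		Let $\Omega$ be the unit sphere of $\mathbb{C}^q$ and $\Pi(\psi)=q|\psi\rangle\langle\psi|$.
		Schur's lemma gives $Q(\psi\mapsto\langle\psi|a\psi\rangle)=(a+I\tr a)/(q+1)$.
		Hence $a$ is the quantization of $\psi\mapsto\tr(aB_\psi)$, where $B_\psi:=(q+1)|\psi\rangle\langle\psi|-I$ has trace norm $2q-1$.
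		It follows that \emph{every} self-adjoint $\Phi$ on $\mathbb{C}^q\otimes\mathbb{C}^q$ equals $Q(\varphi)$ for a real $\varphi$ with $\|\varphi\|_\infty\leq4q^2\|\Phi\|$.
	\end{enumerate}
\end{example}

\subsection{Centred interactions}
\label{Subsec: centred}

All estimates depend on one large parameter $K\geq3$, through the numbers
\begin{align}\label{Eq: parameters}
	\lambda:=K^{12}\,,
	\qquad
	\eta:=K^{-180}\,,
	\qquad
	\theta:=\frac{1}{4K\lambda^3}\,.
\end{align}
Fix quantization maps $Q_x$ and faithful states $\rho_x$, and set $\rho_\Lambda:=\bigotimes_{x\in\Lambda}\rho_x$.
Let $J=(J_{xy})_{x,y\in V}$ be a symmetric matrix with zero diagonal such that
\begin{align}\label{Eq: J}
	0\leq J_{xy}\leq\eta\,,
	\qquad
	\sum_yJ_{xy}\leq1-\frac1K\,.
\end{align}
A \textbf{bond} is a subset of $V$ with one or two elements, and we put $J_{\{x,y\}}:=J_{xy}$ and $J_{\{x\}}:=\eta$.
A family $h_e\in\A_e$, indexed by the bonds, is a \textbf{$K$-centred interaction} if:
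\begin{enumerate}[(a)]
	\item\label{Ass: size}
	$h_{xy}=e^{i\alpha_{xy}}Q(\varphi_{xy})$ with $\alpha_{xy}$ and $\varphi_{xy}$ real and $\|\varphi_{xy}\|_\infty\leq KJ_{xy}$, while $\|h_x\|\leq\eta$;

	\item\label{Ass: centred}
	$(\rho_x\otimes\id)(h_{xy})=0$, $(\id\otimes\rho_y)(h_{xy})=0$ and $\rho_x(h_x)=0$;

	\item\label{Ass: stable}
	$|(\mu\otimes\mu')(h_{xy})|\leq J_{xy}\big[D(\mu\|\rho_x)+D(\mu'\|\rho_y)\big]$ for all states $\mu$ on $\A_x$ and $\mu'$ on $\A_y$.
\end{enumerate}
The $h_e$ need not be self-adjoint.
Condition \eqref{Ass: stable} and the row sums in \eqref{Eq: J} carry the sharp constant, whereas \eqref{Ass: size} allows a large loss.
For $A\in\A_\Lambda$ we define
\begin{align*}
	Z_\Lambda[A]:=\tr\Big[A\exp\Big(\log\rho_\Lambda+\sum_{e\subset\Lambda}h_e\Big)\Big]\,,
	\qquad
	Z_\Lambda:=Z_\Lambda[I]\,,
	\qquad
	Z_\varnothing:=1\,.
\end{align*}

\subsection{A mean-field bound for amplified couplings}
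\label{Subsec: mean field}

The next proposition bounds the cost of multiplying the couplings at some sites by large factors.
The cost is small if those sites are sparse, as measured by $J$.

\begin{proposition}\label{Prop: mean field}
	Let $h$ be $K$-centred, let $\Lambda\subset V$ and let $\lambda_x\in[1,\lambda]$ for $x\in\Lambda$.
	Set $\xi_x:=\lambda_x$ if $x\in\Lambda$ and $\lambda_x>1$, and $\xi_x:=0$ otherwise.
	If $z_e\in\mathbb{C}$ and $|z_e|\leq\prod_{x\in e}\lambda_x$, then
	\begin{align*}
		\log\tr\exp\Big(\log\rho_\Lambda+\re\sum_{e\subset\Lambda}z_eh_e\Big)
		\leq K^3\langle\xi,(J+J^2)\xi\rangle+\theta|\Lambda|\,.
	\end{align*}
\end{proposition}

\begin{proof}
	The one-site bonds change the left-hand side by at most $\lambda\eta|\Lambda|$, so we leave them aside.
	Write $H_{xy}:=\re(z_{xy}h_{xy})=Q(\psi_{xy})$, where $\|\psi_{xy}\|_\infty\leq MJ_{xy}$ and $M:=K\lambda^2$.
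	Let $H:=\sum H_{xy}$; here and below, sums over pairs are unordered.
	In view of \eqref{Eq: variational} we fix a state $\omega$ on $\A_\Lambda$, set $D:=D(\omega\|\rho_\Lambda)$, and estimate $\omega(H)-D$.

	\emph{Product states.}
	Let $\mu=\bigotimes_x\mu_x$ and $D_x:=D(\mu_x\|\rho_x)$.
	If $\xi_x=\xi_y=0$, then $|\mu(H_{xy})|\leq J_{xy}(D_x+D_y)$ by \eqref{Ass: stable}.
	If $\xi_x=0<\xi_y$, we may replace $\mu_x$ with $\mu_x-\rho_x$ by \eqref{Ass: centred}, and Pinsker's inequality gives $|\mu(H_{xy})|\leq KJ_{xy}\xi_y\sqrt{2D_x}$.
	If $\xi_x,\xi_y>0$, then $|\mu(H_{xy})|\leq KJ_{xy}\xi_x\xi_y$.
	Since $K(J\xi)_x\sqrt{2D_x}\leq D_x/(2K)+K^3(J\xi)_x^2$, we obtain
	\begin{align}\label{Eq: product bound}
		\mu(H)\leq\Big(1-\frac1{2K}\Big)\sum_xD_x+K^3\langle\xi,(J+J^2)\xi\rangle\,.
	\end{align}

	\emph{Conditioning.}
	Consider the classical measures $\nu:=\omega\circ Q_\Lambda$ and $\pi:=\rho_\Lambda\circ Q_\Lambda$, the second of which is a product.
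	For $S\subset\Lambda$ let $F(S)\in[0,D]$ be the relative entropy of their marginals on $S$.
	For distinct $x,y\notin S$,
	\begin{align*}
		F(S\cup\{x,y\})-F(S\cup\{x\})-F(S\cup\{y\})+F(S)=I_\nu(\sigma_x:\sigma_y\,|\,\sigma_S)\geq0\,,
	\end{align*}
	where $I_\nu$ is the conditional mutual information.
	Let $S$ contain each site independently with probability $t$, and put $\phi(t):=\E F(S)$.
	Then
	\begin{align*}
		\phi''(t)=2\sum_{\{x,y\}}I_{xy}(t)\,,
		\qquad
		I_{xy}(t):=\E\,I_\nu(\sigma_x:\sigma_y\,|\,\sigma_{S\setminus\{x,y\}})\,.
	\end{align*}
	As $\phi(0)=0$, $\phi'(0)\geq0$ and $\phi(1)\leq D$, Taylor's formula gives $\int_0^1(1-t)\phi''(t)\dd t\leq D$.
	We can therefore fix $t\leq\sqrt\eta$ such that $\sum I_{xy}(t)\leq D/\sqrt\eta$.

	Now measure the sites of $S$ by means of $\bigotimes_{x\in S}\Pi_x$.
	For $x\notin S$ let $\mu_x$ be the state of the site $x$ conditioned on the outcome $\sigma_S$, and for $x\in S$ let $\mu_x:=\rho_x$.
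	This defines a random product state $\mu$.
	Monotonicity and superadditivity of the relative entropy give $\E\sum_xD_x\leq D$, where $\E$ now also averages over $\sigma_S$.

	\emph{Comparison.}
	A pair meets $S$ with probability at most $2\sqrt\eta$, and in that case $\mu(H_{xy})=0$.
	Otherwise $\mu(H_{xy})$ is the integral of $\psi_{xy}$ against the product of the conditional laws of $\sigma_x$ and $\sigma_y$, while $\omega(H_{xy})$ is the average of its integral against their joint conditional law.
	The inequalities of Pinsker, Jensen and Cauchy-Schwarz yield
	\begin{align*}
		|\omega(H)-\E\mu(H)|
		&\leq M\sum_{\{x,y\}}J_{xy}\Big(2\sqrt\eta+\sqrt{2I_{xy}(t)}\Big)
		\\
		&\leq M\sqrt\eta\,|\Lambda|+M\big(\sqrt\eta\,|\Lambda|D\big)^{1/2}
		\leq\frac D{2K}+KM^2\sqrt\eta\,|\Lambda|\,,
	\end{align*}
	where we used $\sum J_{xy}\leq|\Lambda|/2$ and $\sum J_{xy}^2\leq\eta|\Lambda|/2$.
	Adding the average of \eqref{Eq: product bound} we find
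	$\omega(H)-D\leq K^3\langle\xi,(J+J^2)\xi\rangle+KM^2\sqrt\eta\,|\Lambda|$.
	Finally, $KM^2\sqrt\eta+\lambda\eta\leq2K^{-39}\leq\theta$.
\end{proof}

\section{A Kirkwood-Salsburg equation up to the mean-field temperature}
\label{Sec: KS}

This section contains the main estimate of the paper.

\begin{theorem}\label{Thm: centred}
	There is an absolute constant $K_0$ with the following property.
	If $K\geq K_0$ and $h$ is a $K$-centred interaction on $V$, then $Z_V\neq0$ and
	\begin{align}\label{Eq: ratio}
		\Big|\frac{Z_V}{Z_{V\setminus\{o\}}}-1\Big|\leq\frac\theta2
		\qquad\forall o\in V\,.
	\end{align}
	Moreover, $|Z_V[A]|\leq e^{9|X|}\|A\|\,|Z_V|$ for all $X\subset V$ and $A\in\A_X$.
\end{theorem}

We first describe the mechanism.
Because of \eqref{Ass: centred}, the diagrams in the expansion of $Z_V$ have no leaves, so they consist of chains which meet at branching sites.
Lemma \ref{Lem: strands} shows that a long chain costs at most $J_{xy}$ per bond, up to a constant per chain.
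To pay for these constants we need a small factor at each branching site.
We obtain it by uncovering only a sparse part of the diagram and summing over the rest.
A branching site must carry further bonds, and Proposition \ref{Prop: mean field}, combined with the Schwarz lemma, shows that this requirement is costly.
The exploration is defined in Section \ref{Subsec: exploration}, and the proof is completed in Section \ref{Subsec: solution}.

\subsection{Diagrams and strands}
\label{Subsec: strands}

\begin{remark}\label{Rmk: Duhamel}
	We gather here the facts about the Duhamel expansion which are used below.
	\begin{enumerate}[(i)]
		\item
		For matrices $L,B_1,\ldots,B_n$ and times $0\leq s_1\leq\ldots\leq s_n\leq1$ set
		\begin{align*}
			\langle B_1(s_1)\cdots B_n(s_n)\rangle_L
			:=\tr\big[e^{s_1L}B_1e^{(s_2-s_1)L}B_2\cdots B_ne^{(1-s_n)L}\big]\,.
		\end{align*}
		For unordered times the factors are first sorted by time.
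		The bracket is multilinear, and it factorizes on elementary tensors when $L=L'\otimes I+I\otimes L''$.
		Duhamel's formula reads
		\begin{align*}
			\partial_{t_1}\cdots\partial_{t_n}\tr\big[Ae^{L+\sum_it_iB_i}\big]\Big|_{t=0}
			=\int_{[0,1]^n}\langle A(0)B_1(s_1)\cdots B_n(s_n)\rangle_L\,\dd s\,.
		\end{align*}

		\item
		In every Schatten norm $\|e^L\|_p\leq\|e^{\re L}\|_p$, \textit{cf.} \cite[Thm. IX.3.1]{Bh}.
		H\"older's inequality then gives
		\begin{align}\label{Eq: Holder}
			|\langle B_1(s_1)\cdots B_n(s_n)\rangle_L|\leq\tr e^{\re L}\prod_i\|B_i\|\,.
		\end{align}

		\item
		Fix $X\subset V$ and $A\in\A_X$.
		A \textbf{diagram} $g$ assigns an integer $g_e\geq0$ to each bond, and its \textbf{degree} at $v$ is $d_v(g):=\sum_{e\ni v}g_e$.
		Let $w(g)$ be the coefficient of $\prod_et_e^{g_e}$ in the entire function $\tr[A\exp(\log\rho_V+\sum_et_eh_e)]$.
		Then $Z_V[A]=\sum_gw(g)$, and the sum converges absolutely.
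		Since $\langle a(s)\rangle_{\log\rho_v}=\rho_v(a)$, condition \eqref{Ass: centred} implies $w(g)=0$ if $d_v(g)=1$ for some $v\notin X$.
		Diagrams without such a site are called \textbf{admissible}.
	\end{enumerate}
\end{remark}

A \textbf{strand} is a sequence of distinct bonds $e_i=\{v_{i-1},v_i\}$, $1\leq i\leq n$.
Its \textbf{interior} sites $v_1,\ldots,v_{n-1}$ must be distinct, and different from the \textbf{ends} $v_0,v_n$.
The strand is \textbf{closed} if $v_0=v_n$.
If $n\geq2$ we also allow either end to be absent, which means that $e_1=\{v_1\}$ or $e_n=\{v_{n-1}\}$ is a one-site bond.

\begin{lemma}\label{Lem: strands}
	Let $\Lambda,R\subset V$ be disjoint.
	Let $\gamma$ be a diagram which consists of bond-disjoint strands, whose interiors partition $R$ and whose ends lie in $\Lambda$, and of further pairs $e\subset\Lambda$ with $\gamma_e\geq2$.
	Set
	\begin{align*}
		\mathsf{a}(\gamma):=\prod_{\text{strands}}\Big(4K^4\prod_{i=1}^nJ_{e_i}\Big)
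		\prod_{e\colon\gamma_e\geq2}\frac{(KJ_e)^{\gamma_e}}{\gamma_e!}\,.
	\end{align*}
	Then for all $A,L\in\A_\Lambda$ the coefficient of $\prod_et_e^{\gamma_e}$ in
	$\tr_{\Lambda\cup R}[A\exp(L+\log\rho_R+\sum_{e\subset\Lambda\cup R}t_eh_e)]$
	has modulus at most $\|A\|\,\mathsf{a}(\gamma)\tr_\Lambda e^{\re L}$.
\end{lemma}

\begin{proof}
	We write the coefficient by Duhamel's formula.
	Since $\|h_e\|\leq KJ_e$, the multiple bonds and the strands with $n\leq4$ are covered by \eqref{Eq: Holder}.
	For a strand with $n\geq5$, let $s_i$ be the time of $e_i$.
	We take the trace over its interior sites and integrate over $s_3,\ldots,s_{n-2}$.
	The result is a tensor $\sum_\alpha b_\alpha\otimes b'_\alpha\in\A_{v_0}\otimes\A_{v_n}$, whose two factors are inserted at the times $s_1$ and $s_n$; at an absent end the algebra is $\mathbb{C}$.
	By \eqref{Eq: Holder} it is enough to find, for all values of the remaining times, such a representation with
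	\begin{align}\label{Eq: projective}
		\sum_\alpha\|b_\alpha\|\|b'_\alpha\|\leq4K^4\prod_{i=1}^nJ_{e_i}\,.
	\end{align}

	\emph{An interior site.}
	Work in an eigenbasis of $\rho_v$, with eigenvalues $p_l$.
	Insertions $a,a'$ at times $s,s'$ contribute
	\begin{align*}
		T_t(a,a'):=\sum_{l,m}p_l^{1-t}p_m^t\,a_{lm}a'_{ml}\,,
		\qquad t:=s'-s\bmod1\,.
	\end{align*}
	Let $c_{lm}(k):=\int_0^1p_l^{1-t}p_m^te^{-2\pi ikt}\dd t$ for $k\in\mathbb{Z}$, and let $\widehat T_k$ be the corresponding Fourier coefficient of $T$.
	We have $|c_{lm}(k)|=|c_{ml}(k)|\leq c_{lm}(0)$ and, by Parseval's identity,
	$\sum_k|c_{lm}(k)|^2=\frac12(p_l+p_m)c_{lm}(0)$.
	Introduce two Hilbert norms on $\A_v$,
	\begin{align*}
		\|a\|_0^2:=\sum_{l,m}c_{lm}(0)|a_{lm}|^2\,,
		\qquad
		\|a\|_+^2:=\tfrac12\rho_v(a^*a+aa^*)\leq\|a\|^2\,.
	\end{align*}
	With respect to $\|\cdot\|_0$, the functionals $\widehat T_k(a,\cdot)$ and $\widehat T_k(\cdot,a)$ have norm $N_k(a)$, where $N_k(a)^2=\sum_{l,m}|a_{lm}|^2|c_{lm}(k)|^2/c_{lm}(0)$.
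	Therefore
	\begin{align}\label{Eq: site bounds}
		N_k(a)\leq\|a\|_0\,,
		\qquad
		\sum_kN_k(a)^2=\|a\|_+^2\,,
		\qquad
		|T_t(a,a')|\leq2\|a\|_+\|a'\|_+\,,
	\end{align}
	the last bound being a consequence of $p_l^{1-t}p_m^t\leq p_l+p_m$.

	\emph{A pair.}
	Let $b\in\A_x$ be self-adjoint with $\rho_x(b)=0$, and let $\mu_t$ be the state proportional to $e^{\log\rho_x+tb}$.
	Then $\mu_t=\rho_x+t\widehat T_0(b,\cdot)+O(t^2)$ and $D(\mu_t\|\rho_x)=t^2\|b\|_0^2/2+O(t^3)$.
	Inserting two such states in \eqref{Ass: stable}, using \eqref{Ass: centred} and letting $t\to0$, we find
	\begin{align*}
		\big|\big(\widehat T_0(b,\cdot)\otimes\widehat T_0(b',\cdot)\big)(h_{xy})\big|\leq J_{xy}
		\qquad\text{if }\|b\|_0,\|b'\|_0\leq1\,.
	\end{align*}
	The restriction to centred $b,b'$ can be dropped, because $\widehat T_0(I,\cdot)=\rho_x$ and \eqref{Ass: centred} holds.
	In self-adjoint $\|\cdot\|_0$-orthonormal bases the coefficient matrix of $h_{xy}$ is real up to a phase, so its operator norm is at most $J_{xy}$.
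	Thus, for every complex linear functional $\ell$ on $\A_x$ of norm $N$ with respect to $\|\cdot\|_0$,
	\begin{align}\label{Eq: bond bound}
		\|(\ell\otimes\id)(h_{xy})\|_0\leq J_{xy}N\,.
	\end{align}
	Furthermore, by \eqref{Eq: Schwarz}, $Q_x$ is a contraction from $L^2(\rho_x\circ Q_x)$ to $(\A_x,\|\cdot\|_+)$.
	Hence, in $\|\cdot\|_+$-orthonormal bases, the coefficient matrix of $h_{xy}$ has Hilbert-Schmidt norm at most $KJ_{xy}$.

	\emph{The whole strand.}
	Contracting the sites $v_2,\ldots,v_{n-2}$ with the bonds $e_3,\ldots,e_{n-2}$ gives a bilinear form $\mathcal{B}$ on $\A_{v_2}\times\A_{v_{n-2}}$.
	The time integral is a convolution on $\mathbb{R}/\mathbb{Z}$ of at least two bounded functions.
	It is therefore continuous in $s_{n-1}-s_2$, with Fourier coefficients $\widehat T_kh_{e_3}\widehat T_k\cdots h_{e_{n-2}}\widehat T_k$.
	Applying \eqref{Eq: bond bound} and \eqref{Eq: site bounds} alternately,
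	\begin{align*}
		|\mathcal{B}(a,a')|
		\leq\prod_{i=3}^{n-2}J_{e_i}\sum_kN_k(a)N_k(a')
		\leq\prod_{i=3}^{n-2}J_{e_i}\,\|a\|_+\|a'\|_+\,.
	\end{align*}
	Next we attach $h_{e_2}$ and $h_{e_{n-1}}$.
	This multiplies the matrix of $\mathcal{B}$ on each side by a Hilbert-Schmidt matrix.
	The singular value decomposition of the product is a tensor $\sum_\alpha\tau_\alpha u_\alpha\otimes u'_\alpha\in\A_{v_1}\otimes\A_{v_{n-1}}$ with $\|u_\alpha\|_+=\|u'_\alpha\|_+=1$ and $\sum_\alpha|\tau_\alpha|\leq K^2\prod_{i=2}^{n-1}J_{e_i}$.
	Finally, $T_t(\cdot,u_\alpha)$ has norm at most $2$ with respect to the operator norm, so
	$\|(\id\otimes T_t(\cdot,u_\alpha))(h_{e_1})\|\leq2KJ_{e_1}$.
	The same holds at the other end, which proves \eqref{Eq: projective}.
\end{proof}

\subsection{Exploration of a diagram}
\label{Subsec: exploration}

Let $P:=e^\theta J$ and $G:=\sum_{n\geq0}P^n$.
The entries of $P$ are at most $2\eta$ and its row sums are at most $1-1/(2K)$.
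Thus $G$ is symmetric, its row sums are at most $2K$, and $GJ\leq G$ entrywise.

Fix $X\subset V$, $A\in\A_X$, a root $o\in V$ and an ordering of the bonds.
We explore an admissible diagram $g$ in steps, keeping track of a set $Y$ of \textbf{nodes}, a set $R$ of \textbf{interior sites}, and a set of \textbf{recorded} bonds, for which $g_e$ is known.
Initially $Y=X$ and the other two sets are empty.
The nodes determine
\begin{align}\label{Eq: U}
	u:=G1_Y\,,
	\qquad
	U:=\{o\}\cup\{v\in V\,|\,u(v)\geq\lambda^{-3}\}\,.
\end{align}
Both increase with $Y$, and
\begin{align}\label{Eq: size of U}
	Y\subset U\,,
	\qquad
	\sum_vu(v)\leq2K|Y|\,,
	\qquad
	|U|\leq1+2K\lambda^3|Y|\,.
\end{align}

In each \textbf{step} we record the first unrecorded pair $\{x,y\}$ with $x\in U$ and $y\notin U$.
If there is none, the exploration ends.
\begin{itemize}
	\item
	If $g_{xy}=0$, nothing else happens.

	\item
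	If $g_{xy}\geq2$, we add $x$ and $y$ to $Y$.

	\item
	If $g_{xy}=1$, we walk along $g$ away from this bond, first starting at $y$ and then starting at $x$.
	At each site $v$ of a walk, including the initial one, we use the first applicable rule:
	\begin{enumerate}[1.]
		\item if $v$ is a node, stop;
		\item if the walk started at $y$ and $v=x$, add $x$ to $Y$ and stop;
		\item if $d_v(g)\geq3$, add $v$ to $Y$, call it a \textbf{branching node}, and stop;
		\item otherwise $d_v(g)=2$: add $v$ to $R$, record all bonds containing $v$, and follow the second occupied bond, stopping if it is a one-site bond.
	\end{enumerate}
\end{itemize}
In the last case the step uncovers one strand.
Rule 3 reveals only the inequality $d_v(g)\geq3$, and not which further bonds at $v$ are occupied.
After every step, each recorded bond with $g_e>0$ is contained in $Y\cup R$, and each bond meeting $R$ is recorded.
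In particular no later step visits $R$, and $Y\cap R=\varnothing$.

When a branching node $v$ is created we assign to it a number $\lambda_v\in[1,\lambda]$ by
\begin{align}\label{Eq: amplification}
	\lambda_v^{-1}:=\min\big\{1,\max\{\lambda^{-1},K^3\lambda\epsilon_v\}\big\}\,,
	\qquad
	\epsilon_v:=\big((J+J^2)1_Y\big)(v)\,,
\end{align}
where $Y$ is the set of nodes at the beginning of that step.
All other sites have $\lambda_v:=1$.
For a branching node this choice gives
\begin{align}\label{Eq: amplification properties}
	\lambda_v^{-2}\leq\lambda^{-2}+K^3\lambda\epsilon_v\,,
	\qquad
	\lambda_v>1\ \Longrightarrow\ K^3\lambda\lambda_v\epsilon_v\leq1\,.
\end{align}

The \textbf{transcript} $\mathsf{t}$ of $g$ is the list of the outcomes of all steps.
It determines the final sets $Y,R,U$, the \textbf{cluster} $\C:=U\cup R$, and the diagram $\gamma$ which equals $g$ on the recorded bonds and vanishes elsewhere.
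Set $k_v:=\max\{0,3-d_v(\gamma)\}\in\{0,1,2\}$ for branching nodes and $k_v:=0$ for all other sites.

\begin{lemma}\label{Lem: KS}
	The following Kirkwood-Salsburg equation holds:
	\begin{align}\label{Eq: KS}
		Z_V[A]=\sum_{\mathsf{t}}W(\mathsf{t})\,Z_{V\setminus\C}\,,
	\end{align}
	with coefficients which satisfy
	\begin{align}\label{Eq: W bound}
		|W(\mathsf{t})|\leq\|A\|\,\mathsf{a}(\gamma)\,(3e^3)^{|Y|}e^{\theta|U|}\prod_v\lambda_v^{-k_v}\,.
	\end{align}
\end{lemma}

\begin{proof}
	An admissible $g$ has transcript $\mathsf{t}$ if and only if it agrees with $\gamma$ on the recorded bonds and has degree at least $3$ at the branching nodes.
	When summing $w(g)$ over such diagrams we may drop admissibility, by Remark \ref{Rmk: Duhamel}.
	All bonds between $\C$ and $V\setminus\C$ are recorded and empty, and no condition involves the bonds inside $V\setminus\C$.
	As $X\subset\C$, the sum factorizes.
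	This gives \eqref{Eq: KS} with $W(\mathsf{t})=\sum_{g'}w(\gamma+g')$.
	Here $g'$ runs over the diagrams which are supported on the set $E'$ of unrecorded bonds in $\C$ and satisfy $d_v(g')\geq k_v$ for all $v$.

	The bonds of $E'$ are contained in $\Lambda:=U\setminus R$.
	Introduce complex variables $\zeta_v$ for $v\in Y$, put $\zeta_v:=1$ for the other sites, and let
	\begin{align*}
		f(\zeta):=\sum_{g'}w(\gamma+g')\prod_{v\in Y}\zeta_v^{d_v(g')}\,,
	\end{align*}
	where now $g'$ is any diagram supported on $E'$.
	This is the coefficient estimated in Lemma \ref{Lem: strands}, for $L=\log\rho_\Lambda+\sum_{e\in E'}(\prod_{v\in e}\zeta_v)h_e$.
	By that lemma and Proposition \ref{Prop: mean field}, on the polydisc $|\zeta_v|\leq\lambda_v$ we have
	\begin{align*}
		|f(\zeta)|\leq\|A\|\,\mathsf{a}(\gamma)\exp\big(K^3\langle\xi,(J+J^2)\xi\rangle+\theta|U|\big)\,.
	\end{align*}
	In the quadratic form we assign each pair of nodes created in different steps to the later node.
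	A step creates at most two nodes, and the entries of $J+J^2$ are at most $2\eta$.
	Hence \eqref{Eq: amplification properties} gives
	\begin{align*}
		K^3\langle\xi,(J+J^2)\xi\rangle
		\leq2\sum_{v\colon\lambda_v>1}K^3\lambda\lambda_v\epsilon_v+4K^3\lambda^2\eta|Y|
		\leq3|Y|\,.
	\end{align*}

	For each $v\in Y$ in turn, delete from $f$ the terms of degree less than $k_v$ in $\zeta_v$.
	Since $k_v\leq2$, Cauchy's estimates show that each such operation multiplies the supremum on the polydisc by at most $3$.
	The resulting function is divisible by $\prod_v\zeta_v^{k_v}$ and equals $W(\mathsf{t})$ at $\zeta=(1,\ldots,1)$.
	The maximum principle, applied to the quotient, gives \eqref{Eq: W bound}.
\end{proof}

\subsection{Solution of the equation}
\label{Subsec: solution}

\begin{proof}[Proof of Theorem \ref{Thm: centred}]
	We distribute the right-hand side of \eqref{Eq: W bound} among the steps, and then sum over the steps one at a time.
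	Put $\kappa:=3e^5$.

	\emph{The weight of a step.}
	For a branching node,
	$\lambda_v^{-k_v}=\lambda_v^{-2}\lambda_v^{\min\{2,d_v(\gamma)-1\}}$.
	Thus $\prod_v\lambda_v^{-k_v}$ is at most the product of the following charges: $\lambda_v^{-2}$ for the strand end which creates a branching node $v$, $\lambda$ for every other strand end, and $\lambda^4$ for every multiple bond.
	Absent ends carry no charge.
	We give the outcome $g_{xy}=0$ the weight $1$.
	The weight of any other outcome is the product of its factor in $\mathsf{a}(\gamma)$, its charges, a factor $e^\theta$ for each new interior site, and $\kappa^2$.
	By \eqref{Eq: size of U} we have $2\theta|U|\leq1+|Y|$.
	Since a step creates at most two nodes, \eqref{Eq: W bound} implies
	\begin{align}\label{Eq: product of weights}
		|W(\mathsf{t})|e^{\theta|\C|}
		\leq e^2\kappa^{|X|}\|A\|\,e^{-1-|Y|}\prod_{\text{steps}}(\text{weight})\,.
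	\end{align}

	\emph{The sum over one step.}
	Fix the history before a step, with its current $Y$, $u$, $U$, and let $\{x,y\}$ be the pair to be recorded.
	Let $\mathsf{s}$ be the total weight of the possible outcomes with $g_{xy}>0$.
	We claim that, for an absolute constant $c$,
	\begin{align}\label{Eq: one step}
		\mathsf{s}\leq cK^{-2}J_{xy}\big(\lambda^{-3}+u(x)\big)\,.
	\end{align}
	A strand has fewer interior sites than bonds, so the factors $e^\theta$ are absorbed by replacing each $J_e$ with $e^\theta J_e$.

	Consider first the strands which are not closed.
	Each of the two walks ends at some site $v$ in one of three ways.
	It may reach an old node, with charge $\lambda$.
	It may create a branching node, with charge bounded by \eqref{Eq: amplification properties}.
	It may also take the one-site bond, with factor $e^\theta\eta\leq\lambda^{-2}$.
	Together these possibilities contribute at most $p(v)$, where
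	\begin{align*}
		p:=2\lambda^{-2}+K^3\lambda(I+J+J^2)1_Y\,,
		\qquad\text{so that}\qquad
		Gp\leq3K^3\lambda(\lambda^{-3}+u)\,.
	\end{align*}
	We now sum over all pairs of walks, ignoring self-avoidance.
	Since $y\notin U$ we have $u(y)<\lambda^{-3}$, and the total is at most
	\begin{align*}
		4K^4\kappa^2\,(Gp)(x)\,P_{xy}\,(Gp)(y)
		\leq144\kappa^2K^{10}\lambda^{-1}J_{xy}\big(\lambda^{-3}+u(x)\big)\,.
	\end{align*}
	This has the form \eqref{Eq: one step}, because $K^{10}\lambda^{-1}=K^{-2}$.

	For a closed strand the two walks end at the same site.
	As $x\neq y$,
	\begin{align*}
		(G^2)_{xy}=\sum_{n\geq1}(n+1)(P^n)_{xy}
		\leq2\eta\sum_{n\geq1}(n+1)\Big(1-\frac1{2K}\Big)^{n-1}\leq16K^2\eta\,.
	\end{align*}
	Closed strands therefore contribute at most $4K^4\kappa^2\lambda^2P_{xy}(G^2)_{xy}\leq128\kappa^2K^6\lambda^2\eta J_{xy}$.
	Multiple bonds contribute at most $\kappa^2\lambda^4\sum_{m\geq2}(KJ_{xy})^m/m!\leq\kappa^2K^2\lambda^4\eta J_{xy}$.
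	By \eqref{Eq: parameters} each of these two terms is at most $128\kappa^2K^{-2}\lambda^{-3}J_{xy}$, which proves \eqref{Eq: one step}.

	\emph{The sum over transcripts.}
	Along a transcript each pair starts at most one step, and $u$ and $U$ only increase.
	In terms of their final values, \eqref{Eq: one step} and \eqref{Eq: size of U} give, for $K\geq4c$,
	\begin{align*}
		\sum_{\text{steps}}\mathsf{s}
		\leq cK^{-2}\sum_{x\in U}\big(\lambda^{-3}+u(x)\big)
		\leq cK^{-2}\big(\lambda^{-3}+4K|Y|\big)
		\leq1+|Y|\,.
	\end{align*}
	Hence $e^{-1-|Y|}\leq\prod_{\text{steps}}(1+\mathsf{s})^{-1}$, and \eqref{Eq: product of weights} becomes
	\begin{align}\label{Eq: probability}
		|W(\mathsf{t})|e^{\theta|\C|}\leq e^2\kappa^{|X|}\|A\|\,\mathbb{P}(\mathsf{t})\,,
		\qquad
		\mathbb{P}(\mathsf{t}):=\prod_{\text{steps}}\frac{\text{weight}}{1+\mathsf{s}}\,.
	\end{align}
	Given the history, the factors in $\mathbb{P}$ of the possible outcomes of the next step add up to at most one.
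	The number of steps is at most the number of pairs, so $\sum_{\mathsf{t}}\mathbb{P}(\mathsf{t})\leq1$.

	\emph{Induction on the volume.}
	The restriction of a $K$-centred interaction to a subset is $K$-centred.
	We may thus assume that non-vanishing and \eqref{Eq: ratio} hold for all proper subsets of $V$.
	As $1-\theta/2\geq e^{-\theta}$ and $o\in\C$, removing one site at a time gives $|Z_{V\setminus\C}|\leq e^{\theta|\C|}|Z_{V\setminus\{o\}}|$.

	Take $X=\varnothing$ and $A=I$, and let $\mathsf{t}_0$ be the transcript in which every step finds $g_{xy}=0$.
	Its cluster is $\{o\}$ and $W(\mathsf{t}_0)=Z_{\{o\}}$, so that $|W(\mathsf{t}_0)-1|\leq e^\eta-1-\eta\leq\eta^2$.
	In any other transcript the first occupied bond is a pair $\{o,y\}$, found when $u=0$.
	By \eqref{Eq: one step}, $\sum_{\mathsf{t}\neq\mathsf{t}_0}\mathbb{P}(\mathsf{t})\leq cK^{-2}\lambda^{-3}=4c\theta/K$.
	Equations \eqref{Eq: KS} and \eqref{Eq: probability} now give
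	\begin{align*}
		\Big|\frac{Z_V}{Z_{V\setminus\{o\}}}-1\Big|\leq\eta^2+\frac{4e^2c}K\,\theta\leq\frac\theta2\,,
	\end{align*}
	provided that $K_0$ is large enough.
	This proves \eqref{Eq: ratio} and $Z_V\neq0$.

	Finally, let $X\neq\varnothing$, the case $X=\varnothing$ being trivial.
	We now know that $|Z_{V\setminus\C}|\leq e^{\theta|\C|}|Z_V|$.
	Therefore \eqref{Eq: KS} and \eqref{Eq: probability} yield $|Z_V[A]|\leq e^2\kappa^{|X|}\|A\||Z_V|\leq e^{9|X|}\|A\||Z_V|$.
\end{proof}

\section{Sharp thresholds at large degree}
\label{Sec: thresholds}

We now turn to the applications.
Section \ref{Subsec: zeros} reduces a general pair interaction to a centred one.
Sections \ref{Subsec: algorithm} and \ref{Subsec: Neel} treat the computational threshold and the N\'eel temperature.

\subsection{Absence of zeros for general pair interactions}
\label{Subsec: zeros}

In the following statement the inverse temperature is absorbed in the Hamiltonian.
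Distances refer to the graph formed by the pairs with $\Phi_{xy}\neq0$.

\begin{theorem}\label{Thm: zeros}
	Let $K\geq K_0$, let $\Psi_x\in\A_x$ be arbitrary self-adjoint matrices, and let $\Phi_{xy}=Q(\varphi_{xy})$ with $\varphi_{xy}$ real.
	Assume that there are numbers $b_{xy}=b_{yx}$, $x\neq y$, with
	\begin{align*}
		\|\Phi_{xy}\|\leq b_{xy}\leq\frac\eta2\,,
		\qquad
		\|\varphi_{xy}\|_\infty\leq\frac K4b_{xy}\,,
		\qquad
		\sum_{y\neq x}b_{xy}\leq1-\frac2K\,.
	\end{align*}
	Set $H(t):=\sum_x\Psi_x+t\sum_{\{x,y\}}\Phi_{xy}$ and $Z(t):=\tr e^{-H(t)}$.
	Then $Z(t)\neq0$ for all $t\in\mathbb{C}$ with $\dist(t,[0,1])\leq\eta/2$, and for these $t$ the functional $\omega_t(A):=\tr(Ae^{-H(t)})/Z(t)$ satisfies
	\begin{align}\label{Eq: complex expectation}
		|\omega_t(A)|\leq e^{9|X|}\|A\|
		\qquad\forall A\in\A_X\,.
	\end{align}
	Moreover, there is $r>1$, depending only on $K$, such that for $A\in\A_X$ and $A'\in\A_{X'}$
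	\begin{align}\label{Eq: clustering}
		|\omega_1(AA')-\omega_1(A)\omega_1(A')|
		\leq2e^{9(|X|+|X'|)}\|A\|\|A'\|\,r^{-\dist(X,X')}\,.
	\end{align}
\end{theorem}

\begin{remark}\label{Rmk: interpolation}
	Two standard observations will be used here and in the next section.
	\begin{enumerate}[(i)]
		\item
		There are $r>1$ and a polynomial $\phi$ with $\phi(0)=0$ and $\phi(1)=1$ which maps the disc $|z|\leq r$ into the open $\eta/2$-neighbourhood of $[0,1]$, \textit{cf.} \cite[Lem. 2.2.3]{Ba}.
		After a small perturbation its coefficients are rational.

		\item
		Give each pair its own variable $t_e$ and expand around $0$.
		If the variables outside a set $E'$ of pairs vanish, the system factorizes over the connected components of $E'$.
		Hence only monomials with connected support occur in $\log Z$.
		Likewise, in $\omega(A)$ every component of the support of a monomial meets $X$, and in $\omega(AA')-\omega(A)\omega(A')$, for disjoint $X$ and $X'$, some component meets both sets.
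	\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{Thm: zeros}]
	Choose $t_0\in[0,1]$ with $|t-t_0|\leq\eta/2$.
	By Brouwer's theorem the mean-field equations
	\begin{align*}
		\rho_x\propto\exp\Big(-\Psi_x-t_0\sum_{y\neq x}(\id\otimes\rho_y)(\Phi_{xy})\Big)\,,
		\qquad x\in V\,,
	\end{align*}
	have a solution, and the states $\rho_x$ are faithful.
	Let $c_{xy}:=(\rho_x\otimes\rho_y)(\Phi_{xy})$ and
	\begin{align*}
		\Phi_{x|y}:=(\id\otimes\rho_y)(\Phi_{xy})-c_{xy}\,,
		\qquad
		\widetilde\Phi_{xy}:=\Phi_{xy}-\Phi_{x|y}-\Phi_{y|x}-c_{xy}\,.
	\end{align*}
	Up to a multiple of the identity, $-H(t)$ equals $\log\rho_V+\sum_eh_e$, where
	\begin{align*}
		h_{xy}:=-t\widetilde\Phi_{xy}\,,
		\qquad
		h_x:=-(t-t_0)\sum_{y\neq x}\Phi_{x|y}\,.
	\end{align*}
	The matrix $J_{xy}:=(1+\eta)b_{xy}$ satisfies \eqref{Eq: J}, and we check that $h$ is $K$-centred.
	Condition \eqref{Ass: centred} holds by construction.
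	Centring $\varphi_{xy}$ in both variables, with respect to $\rho_x\circ Q_x$ and $\rho_y\circ Q_y$, gives a symbol of $\widetilde\Phi_{xy}$ of norm at most $Kb_{xy}$.
	Also $\|h_x\|\leq2|t-t_0|\leq\eta$, so \eqref{Ass: size} holds.
	Condition \eqref{Ass: stable} follows from Pinsker's inequality:
	\begin{align*}
		|(\mu\otimes\mu')(\widetilde\Phi_{xy})|
		=\big|\big((\mu-\rho_x)\otimes(\mu'-\rho_y)\big)(\Phi_{xy})\big|
		\leq2b_{xy}\sqrt{D(\mu\|\rho_x)D(\mu'\|\rho_y)}\,.
	\end{align*}
	Theorem \ref{Thm: centred} now gives $Z(t)\neq0$ and \eqref{Eq: complex expectation}.

	By Remark \ref{Rmk: interpolation}, the truncated correlation at $t=\phi(z)$ is holomorphic for $|z|\leq r$ and vanishes at $z=0$ to order at least $\dist(X,X')$.
	The Schwarz lemma and \eqref{Eq: complex expectation} imply \eqref{Eq: clustering}.
\end{proof}

\subsection{The computational threshold}
\label{Subsec: algorithm}

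\begin{theorem}\label{Thm: threshold}
	There is an absolute constant $C$ such that the following holds for all $q\geq2$ and $\Delta\geq Cq^{400}$.
	Fix a rational $\beta>0$ with
	\begin{align*}
		\beta\Delta\leq1-\Delta^{-1/200}\,.
	\end{align*}
	Then $\tr e^{-\beta H}$ has an FPTAS on the instances \eqref{Eq: Hamiltonian}.
	The thermal expectation of any $A\in\A_X$ with $\|A\|\leq1$ can be computed deterministically with additive error $\varepsilon$, in time polynomial in the size of the input, $2^{|X|}$ and $1/\varepsilon$.
	Moreover, unless $\mathrm{NP}=\mathrm{RP}$,
	\begin{align}\label{Eq: threshold}
		1-\Delta^{-1/200}\leq\Delta\,\beta_*(\Delta,q)\leq\Delta\operatorname{artanh}\frac1{\Delta-1}=1+O(\Delta^{-1})\,.
	\end{align}
\end{theorem}

\begin{proof}
	Take $K:=2\Delta^{1/200}$.
	If $C$ is large enough, then $K\geq\max\{K_0,16q^2\}$ and $1/\Delta\leq\eta/2$.
	By Example \ref{Ex: quantization}(ii), Theorem \ref{Thm: zeros} applies to $\beta H$, with $b_{xy}=\beta$ on the edges and $b_{xy}=0$ otherwise.
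	Let $n:=|V|$.
	The implicit constants below may depend on $q$, $\Delta$ and $\beta$.

	\emph{Truncation.}
	Let $\phi$ and $r$ be as in Remark \ref{Rmk: interpolation}.
	The function $F(z):=\log[Z(\phi(z))/Z(0)]$, with $F(0)=0$, is holomorphic for $|z|\leq r$.
	Since $|Z(t)|\leq Z(\re t)\leq e^{|t|\beta|\mathcal{E}|}Z(0)$, we have $\re F\leq n$.
	By Carath\'eodory's inequality its $k$-th Taylor coefficient has modulus at most $2nr^{-k}$.
	By \eqref{Eq: complex expectation} the $k$-th coefficient of $\omega_{\phi(z)}(A)$ has modulus at most $e^{9|X|}r^{-k}$.
	To evaluate these functions at $z=1$ with error $\varepsilon/4$ it is thus enough to know their coefficients up to an order $m=O(|X|+\log(n/\varepsilon))$, which we take at least $|X|$.
	As $\phi(0)=0$, these are determined by the coefficients of $\log[Z(t)/Z(0)]$ and $\omega_t(A)$ up to the same order.
	The factor $Z(0)$ is a product of one-site traces.

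	\emph{Computation of the coefficients.}
	For $T\subset V$ let $Z^T(t)$ be the partition function of the system induced on $T$, and set
	\begin{align*}
		\psi_S(t):=\sum_{T\subset S}(-1)^{|S\setminus T|}\log\frac{Z^T(t)}{Z^T(0)}\,,
		\qquad\text{so that}\qquad
		\log\frac{Z(t)}{Z(0)}=\sum_{S\subset V}\psi_S(t)\,.
	\end{align*}
	The series $\psi_S$ collects the monomials whose support covers exactly $S$.
	By Remark \ref{Rmk: interpolation} it vanishes unless $S$ is connected, and it is $O(t^{|S|-1})$.
	Only connected sets with $|S|\leq m+1$ contribute.
	There are at most $n2^{\Delta(m+1)}$ of them, and they can be listed by breadth-first search.
	For $\omega_t(A)$ we use the same inversion over $X\subset T\subset S$.
	In this case a set contributes only if $|S\setminus X|\leq m$ and each of its components meets $X$, which leaves at most $2^{\Delta(|X|+m)}$ sets.

	For each $T$ we need the first $m+1$ Taylor coefficients of a matrix $e^{L_0+tL_1}$ of dimension $e^{O(m)}$.
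	They form the first block row of the exponential of the block matrix with $m+1$ diagonal blocks $L_0$ and with superdiagonal blocks $L_1$.
	This exponential can be computed in time polynomial in its dimension, the norms of $L_0,L_1$ and the number of digits required.
	The remaining operations are performed on power series truncated at order $m$, and the only divisors other than integers are the numbers $Z^T(0)\geq\exp(-\beta|T|\max_x\|\Psi_x\|)$.
	A number of digits polynomial in $m$ and in the size of the input is therefore sufficient.
	The total time is $e^{O(m)}$ times a polynomial in the size, as claimed.

	\emph{Hardness.}
	Let $\varsigma:=\operatorname{diag}(1,-1,\ldots,-1)$ on $\mathbb{C}^q$, and take $\Phi_{xy}=\varsigma\otimes\varsigma$ and $\beta\Psi_x=\frac12\log(q-1)(I-\varsigma)$.
	Then $\tr e^{-\beta H}$ is the partition function of the zero-field Ising antiferromagnet.
	Rounding $\beta\Psi_x$ to accuracy $\varepsilon/n$ changes its logarithm by at most $\varepsilon$.
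	The upper bound in \eqref{Eq: threshold} thus follows from the result of \cite{GSV,SS} recalled in \eqref{Eq: hardness}.
\end{proof}

\subsection{The N\'eel temperature in high dimension}
\label{Subsec: Neel}

For a specific model, condition \eqref{Ass: stable} can be better than the bound by the operator norm.
Let $j\geq1/2$ and $\chi:=j(j+1)/3$, and let $\mathbf{s}_x:=\mathbf{S}_x/\sqrt\chi$ be the normalized spin-$j$ operators.
On the torus $V=(\mathbb{Z}/2N\mathbb{Z})^d$, $N\geq2$, consider the Gibbs state $\langle\,\cdot\,\rangle$ at inverse temperature $\beta$ of
\begin{align*}
	H=\sum_{\{x,y\}\text{ nearest neighbours}}\mathbf{s}_x\cdot\mathbf{s}_y\,.
\end{align*}
Set $\hat s_p:=|V|^{-1/2}\sum_xe^{ip\cdot x}s^3_x$, $\mathcal{G}_p:=\langle\hat s_p^*\hat s_p\rangle$ and $p_*:=(\pi,\ldots,\pi)$.
There is \textbf{N\'eel order} if $\liminf_{N\to\infty}\mathcal{G}_{p_*}/|V|>0$.
We denote by $\beta_{\mathrm{N}}(d,j)$ the infimum of the $\beta$ for which this happens.
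In this normalization mean-field theory predicts $2d\beta_{\mathrm{N}}=1$.

\begin{theorem}\label{Thm: Neel}
	There are absolute constants $d_0$ and $C$ such that, for all $d\geq d_0$ and all $j\geq1/2$,
	\begin{align*}
		1-d^{-1/200}\leq2d\,\beta_{\mathrm{N}}(d,j)\leq1+Cd^{-1/2}\,.
	\end{align*}
	If $2d\beta\leq1-d^{-1/200}$, the spin correlations decay exponentially, uniformly in $N$ and $j$.
	This decay also holds for the ferromagnet.
\end{theorem}

\begin{proof}
	\emph{Absence of order.}
	Let $\rho_x$ be the normalized trace.
	With $v:=t/(2\sqrt\chi)$, the product formula for $\sinh$ gives
	\begin{align*}
		\rho_x(e^{ts^3_x})=\frac{\sinh((2j+1)v)}{(2j+1)\sinh v}
		\leq\exp\Big(\frac{(2j+1)^2-1}6v^2\Big)=e^{t^2/2}\,.
	\end{align*}
	By rotation invariance and \eqref{Eq: variational}, $|\mu(\mathbf{s}_x)|^2\leq2D(\mu\|\rho_x)$ for every state $\mu$.
	Hence $|(\mu\otimes\mu')(\mathbf{s}_x\cdot\mathbf{s}_y)|\leq D(\mu\|\rho_x)+D(\mu'\|\rho_y)$.
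	Moreover, $\mathbf{s}_x\cdot\mathbf{s}_y$ is centred, and by Example \ref{Ex: quantization}(i) it has a Berezin symbol of norm $(j+1)^2/\chi\leq9$.

	Let $2d\beta\leq1-d^{-1/200}$, $K:=2d^{1/200}$ and $r:=1+1/K$.
	For large $d$ and $|z|\leq r$, the interaction $h_{xy}=-z\beta\,\mathbf{s}_x\cdot\mathbf{s}_y$, $h_x=0$, is $K$-centred, with $J_{xy}=r\beta$ on the edges.
	By Theorem \ref{Thm: centred}, $Z_V[s_x^3s_y^3]/Z_V$ is holomorphic in this disc and bounded by $3e^{18}$.
	One-point functions vanish by symmetry, so by Remark \ref{Rmk: interpolation} this function has a zero of order at least $\dist(x,y)$ at the origin.
	At $z=\pm1$ it is therefore bounded by $3e^{18}r^{-\dist(x,y)}$, which excludes N\'eel order.

	\emph{Presence of order.}
	Here we only evaluate the criterion of \cite{DLS} for large $d$.
	Let $b:=2d\beta\in[1,2]$ and $\varepsilon_p:=d^{-1}\sum_i\cos p_i$.
	The infrared bound of \cite{DLS} states that, for $p\neq p_*$, the Duhamel two-point function of $\hat s_p$ is at most $[b(1+\varepsilon_p)]^{-1}$.
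	Let $\mathsf{e}:=-\langle s_x^3s_y^3\rangle$ for neighbouring $x,y$.
	The commutation relations and $\chi\geq1/4$ give
	\begin{align*}
		\beta\big\langle[\hat s_p^*,[H,\hat s_p]]\big\rangle=\frac{2b}\chi(1-\varepsilon_p)\,\mathsf{e}\leq32|\mathsf{e}|\,.
	\end{align*}
	By the spectral representation and $\frac t2\coth\frac t2\leq1+t^2/12$, $\mathcal{G}_p$ exceeds the Duhamel function by at most one twelfth of this quantity.
	Thus
	\begin{align*}
		\mathcal{G}_p\leq\frac1{b(1+\varepsilon_p)}+3|\mathsf{e}|\quad(p\neq p_*)\,,
		\qquad
		\frac1{|V|}\sum_p\mathcal{G}_p=1\,,
		\qquad
		\frac1{|V|}\sum_p\varepsilon_p\mathcal{G}_p=-\mathsf{e}\,.
	\end{align*}
	Write $\int$ for the average over $[-\pi,\pi]^d$.
	The number $I_d:=\int(1+\varepsilon_p)^{-1}$ is the Green function of the simple random walk at the origin, and $I_d=1+O(1/d)$, \textit{cf.} \cite{M}.
	Since $\int\varepsilon_p^2/(1+\varepsilon_p)=I_d-1$, the Cauchy-Schwarz inequality gives $\int|\varepsilon_p|/(1+\varepsilon_p)=O(d^{-1/2})$.
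	Also $\int|\varepsilon_p|\leq(2d)^{-1/2}$.

	Suppose that there is no N\'eel order, and pass to a subsequence along which $\mathcal{G}_{p_*}/|V|\to0$ and $\mathsf{e}$ converges.
	In the limit the second sum rule gives $|\mathsf{e}|\leq O(d^{-1/2})+3|\mathsf{e}|(2d)^{-1/2}$, so that $\mathsf{e}=O(d^{-1/2})$.
	The first sum rule then gives $1\leq I_d/b+O(d^{-1/2})$, that is, $b\leq1+Cd^{-1/2}$.
	Hence there is N\'eel order for $1+Cd^{-1/2}<b\leq2$.
\end{proof}

\begin{remark}\label{Rmk: final}
	We conclude by comparing these results with earlier ones and by stating their limits.
	\begin{enumerate}[(i)]
		\item
		Theorem \ref{Thm: threshold} replaces the constant $e^{-4}$ of \cite{MH,MM} by $1-o(1)$, and \eqref{Eq: threshold} shows that no larger constant is possible.
		The hardness bound comes from a randomized reduction, so it also excludes quantum algorithms unless $\mathrm{NP}\subset\mathrm{BQP}$.
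		Under this assumption, a superpolynomial quantum speed-up for the partition function on the full class \eqref{Eq: Hamiltonian} can only occur in a window of temperatures whose relative width vanishes as $\Delta\to\infty$.

		\item
		If $\Phi_{xy}$ is the Berezin quantization of a potential with $\|\varphi_{xy}\|_\infty\leq1$, then Theorem \ref{Thm: zeros} applies for $\beta\Delta\leq1-\Delta^{-1/200}$, with a lower bound on $\Delta$ which does not depend on $j$.
		Uniformity in the spin, obtained in \cite{DPV,DPV2} for uniqueness of KMS states at small $\beta\Delta$, thus holds for analyticity and clustering up to the mean-field value.
		Unlike those works we treat only weak pair couplings, and we make no claim about uniqueness of KMS states on infinite graphs.

		\item
		The threshold is determined only to leading order.
		We have not optimized the exponents, and the required degree is very large, so nothing is gained for small $\Delta$.
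		Whether $(\Delta-1)\tanh\beta=1$ is the exact threshold for quantum interactions at fixed $\Delta$ remains open.
	\end{enumerate}
\end{remark}

\end{document}
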